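# K₀-regularity and equivariant K-theory of Schubert varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic zero, we prove that Schubert varieties of finite and untwisted affine type are locally K₀-regular. Projective modules over determinantal rings, homogeneous coordinate rings of Schubert varieties, and affine Grassmannian slices are therefore stably free. The main input is a vanishing theorem for Du Bois complexes, which comes from a duality between the logarithmic tangent and cotangent bundles of a Bott–Samelson variety. Over any field, we compute the torus-equivariant K-theory of perfect complexes on Kac–Moody Schubert varieties, in all degrees. Finally, we show that projective Schubert varieties can have nonzero K-groups in every negative degree.

## 1. Introduction

Let $G$ be a split symmetrizable Kac–Moody group over a field $k$, with maximal torus $T$, Borel subgroup $B$, and a standard parabolic subgroup $P$ of finite type. In affine type, $T$ includes loop rotation. A *Schubert union* is a finite union of Schubert varieties in $G/P$, with its reduced structure.

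K-theory always means K-theory of perfect complexes. A ring $R$ is *$K_m$-regular* if $K_m(R)=K_m(R[t_1,\dots,t_r])$ for all $r$.

### Previous results

Löwit [L25] computed the *truncating* invariants, such as homotopy K-theory $KH$, of Schubert varieties in Grassmannians and in the affine Grassmannian of $GL_n$. He expects the same results in all types [L25, L26]. K-theory itself is not truncating. For the $GL_n$ affine Grassmannian, he compared equivariant K-theory with $KH$ and with Hochschild homology after perfection over $\mathbb F_p$ [L24].

The model for our local results is Gubeladze's theorem that projective modules over normal affine toric rings are free [Gu]. Cortiñas, Haesemeyer, Walker and Weibel expressed K-regularity through the Du Bois complexes $\underline\Omega^p$ (see [CHWW10, Sh]). They also gave formulas for cones over smooth varieties [CHWW13].

For generic determinantal varieties, Kim, Perlman and Raychaudhury [KPR] recently proved that $\underline\Omega^p$ has no higher cohomology for $p\le2$, while $\mathcal H^1\underline\Omega^3\neq0$ in general. They also proved vanishing of $\mathcal H^q$ for $q>p$ for the *intersection* Du Bois complexes of these varieties.

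### Results

**Theorem A.** *Let $\operatorname{char}k=0$. Let $Z$ be one of the following:*

1. *an affine open subset of a Schubert union of finite or untwisted affine type;*
2. *the affine cone over a Schubert union of finite type, for any ample line bundle on $G/P$.*

*Then $\mathcal H^q\underline\Omega^p_Z=0$ whenever $q\ge p$ and $q>0$, and $Z$ is $K_0$-regular.*

*For an affine open subset of a Schubert union of any symmetrizable type, the vanishing holds for $q>p$, and the variety is $K_{-1}$-regular.*

**Corollary B.** *Let $\operatorname{char}k=0$. Let $R$ be the coordinate ring of a cone as in (2), or of a Kazhdan–Lusztig slice (§2.1) of finite or untwisted affine type. Then $K_0(R[t_1,\dots,t_r])=\mathbb Z$, and $K_i(R)=0$ for $i<0$. Every finitely generated projective $R[t_1,\dots,t_r]$-module is stably free.*

This covers generic and symmetric determinantal rings, Pfaffian rings, Plücker algebras, matrix Schubert varieties, nilpotent orbit closures in $\mathfrak{gl}_n$, and transversal slices in affine Grassmannians. To my knowledge it is new already for determinantal rings of general rank. The index in Theorem A is sharp: the Schubert singularity $xy=z^2$ is not $K_1$-regular [CHWW13].

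Recall that a localizing invariant is *finitary* if it commutes with filtered colimits.

**Theorem C.** *Let $X$ be a Schubert union over any field. Let $M=T$, or, if $\operatorname{char}k=0$, let $M$ be any standard Levi subgroup of finite type stabilizing $X$. For every finitary $k$-linear localizing invariant $E$,*
$$K_0^M(X)\otimes_{\mathbb Z}E_*(k)\xrightarrow{\ \sim\ }E^M_*(X).$$
*In particular $K^M(X)\simeq KH^M(X)$, and the trace identifies $HH^M(X/k)$ with $K_0^M(X)\otimes k$ in degree zero. Moreover,*
$$K_0^T(X)=\Big\{(f_v)\in\prod_{v\in X^T}R(T)\ :\ f_v\equiv f_{s_\beta v}\bmod (1-e^\beta)\Big\},\tag{1.1}$$
*where $\beta$ runs over the real roots with $s_\beta v\in X^T$.*

The ring (1.1) is the topological equivariant K-theory of the complex Schubert union [KK, HHH]. The complex $HH^M(X/k)$ is the algebra of functions on the derived fixed-point stack. So, once loop rotation is included, the comparisons of [L24] hold in every type and without perfection.

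**Theorem D.** *Let $X$ be a Schubert union over any field, $T'\subset T$ a closed subgroup, and $E$ a $k$-linear truncating invariant. Then*
$$K_0^T(X)\otimes_{R(T)}E_*^{T'}(\mathrm{pt})\xrightarrow{\ \sim\ }E_*^{T'}(X).$$

Together with the computations for a point in [L25], this extends the three main results of that paper to all types, for subgroups of $T$:

- $KH$ is equivariantly formal.
- $K/p\simeq TC/p$ over algebraically closed fields of characteristic $p$.
- $K_0\otimes\mathbb Q\cong HC^-_0$ over $\mathbb Q$.

One might now expect projective Schubert varieties to have no negative K-theory. This is false.

**Theorem E.** *Let $\operatorname{char}k=0$ and $n\ge10$, and let $X$ be the Schubert divisor in $\mathrm{Gr}(3,n)$. Then $K_{9-n}(X)$ has the additive group $k$ as a direct summand.*

I do not prove that the modules in Corollary B are free, nor that Theorem A holds in positive characteristic.

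### Sources of the ideas

Theorem 3.3 was suggested by the Cohen–Macaulay theorem of Bezrukavnikov and Riche for components of the Steinberg variety [BR]. Koszul complexes are used as in Broer [Br97] and Brion [Bri]. The pairing in Proposition 3.1 is modelled on the Maslov form [Th]. The proof of Theorem C follows the method of [HL]. Theorem E was suggested by the Hodge numbers of smooth hyperplane sections of Grassmannians [DV, BFM].

## 2. Preliminaries

A complex is *connective* if it has no cohomology in positive degrees. We write $\pi_i=H^{-i}$. Tensor products of complexes are derived.

### 2.1 Cells and slices

For a $T$-fixed point $v$ of a Schubert union $X$, put
$$C_v=BvP/P\cong\mathbb A^{\ell(v)},\qquad C^v=U^-vP/P,\qquad U_v=vU^-P/P.$$
The *slice* is the affine variety $N_v=N_v(X)=X\cap C^v$. By the Kazhdan–Lusztig lemma ([KL, Lemma A.4]; see also [Ku, Ch. VII]) there is a $T$-equivariant isomorphism
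$$X\cap U_v\cong C_v\times N_v.\tag{2.1}$$

Fix a cocharacter $\gamma$ of $T$ that pairs to at least $2$ with each simple root. The coordinates of $C_v$ then have $\gamma$-degrees $\le-2$. The ring $\mathcal O(N_v)$ is nonnegatively graded, with degree zero part $k$.

List the fixed points $v_1=e,v_2,\dots$ by increasing length. The set $X_i=N_{v_1}\cup\dots\cup N_{v_i}$ is open in $X$ and contains $X\cap U_{v_i}$. The slice $N_{v_i}$ is closed in $X_i$.

### 2.2 Du Bois complexes and K-regularity

For a variety $Z$ in characteristic zero, with cotangent complex $\mathbb L_Z$, put
$$\mathsf H(Z)=\bigoplus_pR\Gamma(Z,\Lambda^p\mathbb L_Z)[p],\qquad \underline{\mathsf H}(Z)=\bigoplus_pR\Gamma(Z,\underline\Omega^p_Z)[p].$$
These are commutative algebras that satisfy Zariski descent and the Künneth formula. The natural map $\mathsf H\to\underline{\mathsf H}$ is an equivalence on smooth varieties. For affine $Z$, the complex $\mathsf H(Z)$ is connective with $\pi_0=\mathcal O(Z)$.

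Consider the following condition on $Z$.

> $(*)$ For every affine open $U\subset Z$, the complex $\underline{\mathsf H}(U)$ is connective and $\mathcal O(U)\to\pi_0\underline{\mathsf H}(U)$ is onto.

Equivalently, $\mathcal H^q\underline\Omega^p=0$ for $q\ge p$, $q>0$, and $\mathcal O\to\mathcal H^0\underline\Omega^0$ is onto. The condition is local, passes to products and retracts, and is insensitive to field extension.

**Lemma 2.1.** *Let $Z$ be affine. If $\underline{\mathsf H}(Z)$ is connective, then $Z$ is $K_{-1}$-regular. If $Z$ satisfies $(*)$, then it is $K_0$-regular.*

*Proof.* Let $\mathcal C^p=\operatorname{cone}(\Lambda^p\mathbb L_Z\to\underline\Omega^p_Z)$, and let $\mathcal C^p_{\mathbb Q}$ be its analogue with differentials over $\mathbb Q$. By [CHWW10, Theorems 0.1 and 0.4], as restated in [Sh, §2], $Z$ is $K_m$-regular if and only if $\mathcal H^q\mathcal C^p_{\mathbb Q}=0$ for $q-p\ge-m$.

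The complex $\mathcal C^p_{\mathbb Q}$ has a finite filtration with quotients $\Omega^r_{k/\mathbb Q}\otimes\mathcal C^{p-r}$, so it suffices to check this for $\mathcal C^p$. Now $\mathcal H^q\mathcal C^p=\mathcal H^q\underline\Omega^p$ for $q>0$, and $\mathcal H^0\mathcal C^0=\operatorname{coker}(\mathcal O\to\mathcal H^0\underline\Omega^0)$. ∎

Schubert unions are defined over $\mathbb Q$, so in §§3–4 we may take $k=\mathbb C$.

## 3. Vanishing above the diagonal

Fix a reduced word $w=s_1\cdots s_n$, with corresponding simple roots $\alpha_1,\dots,\alpha_n$. The Bott–Samelson variety $Y$ parametrizes sequences $(x_0=eB,x_1,\dots,x_n)$ in $G/B$ such that $x_{j-1}$ and $x_j$ have the same image in $G/P_{s_j}$. It is a tower of $\mathbb P^1$-bundles $Y_j\to Y_{j-1}$.

Put $D_j=\{x_{j-1}=x_j\}$. Then $D=\sum D_j$ has simple normal crossings. The map $\pi=x_n:Y\to X_w$ is an isomorphism over $C_w$, and $\pi^{-1}(C_w)=Y\setminus D$.

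Let $\mathfrak g$ be the Kac–Moody algebra, graded by height, with invariant form $(\,,)$. At a point of $Y$, let $\mathfrak b_j$ be the Borel subalgebra of $x_j$. Let $\mathfrak p_j\supset\mathfrak b_{j-1},\mathfrak b_j$ be the minimal parabolic of type $s_j$, and let $\mathfrak r_j$ be its radical.

For large $r$, all the $\mathfrak p_j$, at all points of $Y$, lie in $\mathfrak g_{\ge-r}$. Taking orthogonal complements, their nilradicals contain $\mathfrak g_{>r}$. We replace all these algebras by their images in the finite-dimensional quadratic space
$$\bar{\mathfrak g}=\mathfrak g_{\ge-r}/\mathfrak g_{>r}.$$
They become subbundles of $\bar{\mathfrak g}\otimes\mathcal O_Y$. The subbundle $\mathfrak b_0$ is constant. The subbundle $\mathfrak b_n$ is constant on the fibres of $\pi$, so it is pulled back from the normal variety $X_w$.

**Proposition 3.1.** *There are a vector bundle $\mathcal V$ on $Y$, containing $\mathfrak b_0$ and $\mathfrak b_n$ as subbundles, and a map $\mathcal V\to\bar{\mathfrak g}\otimes\mathcal O_Y$ extending their inclusions, such that*
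$$\mathcal V/\mathfrak b_n\cong T_Y(-\log D),\qquad \mathcal V/\mathfrak b_0\cong\Omega^1_Y(\log D).$$

*Proof.* **Construction.** Locally on $Y$, choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\mathfrak p_j$, conjugate to the Chevalley triple of $\alpha_j$, such that $e,h\in\mathfrak b_{j-1}$ and $x_j=\exp(zf)x_{j-1}$. The function $z$ is a local equation of $D_j$. We have
$$\mathfrak b_{j-1}=\langle e,h\rangle+\mathfrak r_j,\qquad \mathfrak b_j=\langle e',h'\rangle+\mathfrak r_j,$$
where $e'=e-zh-z^2f$ and $h'=h+2zf$. The intersection of sheaves $\mathfrak k_j=\mathfrak b_{j-1}\cap\mathfrak b_j$ is spanned by $\mathfrak r_j$ and
$$2e-zh=2e'+zh'.\tag{3.1}$$
So $\mathfrak k_j$ is a subbundle of corank one in both $\mathfrak b_{j-1}$ and $\mathfrak b_j$. The complements are spanned by $h_j:=h$ and $h'_j:=h'$ respectively.

Let $\mathcal V$ be the quotient of $\mathfrak b_0\oplus\dots\oplus\mathfrak b_n$ that identifies the two copies of each $\mathfrak k_j$. It is an iterated pushout along subbundles. Hence it is a vector bundle containing each $\mathfrak b_j$ as a subbundle. Summation defines the map $\mathcal V\to\bar{\mathfrak g}\otimes\mathcal O_Y$. The elements $h_j\in\mathfrak b_{j-1}$ form a local basis of $\mathcal V/\mathfrak b_n$, and the elements $h'_j\in\mathfrak b_j$ form a local basis of $\mathcal V/\mathfrak b_0$.

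**The first isomorphism.** To $a\in\mathfrak b_j$ assign the tangent vector that fixes $x_1,\dots,x_j$ and moves $x_{j+1},\dots,x_n$ by $a$. The resulting vector fields are tangent to every $D_i$. An element of $\mathfrak k_j$ fixes $x_j$, so its two copies give the same field. We obtain a map $\mathcal V/\mathfrak b_n\to T_Y(-\log D)$.

The tower $(Y_j)$ filters the target, with quotients $(\mathfrak p_j/\mathfrak b_j)(-D_j)$. The field of $h_j$ is vertical over $Y_{j-1}$. Its image in $\mathfrak p_j/\mathfrak b_j$ is $-2zf$, which generates the $j$-th quotient. So the map is an isomorphism.

**The second isomorphism.** It suffices to construct a perfect pairing between $\mathcal V/\mathfrak b_n$ and $\mathcal V/\mathfrak b_0$.

Let $c_j:\mathfrak b_j\to\mathfrak t\otimes\mathcal O_Y$ be the canonical projection to the Cartan subalgebra. Then $c_{j-1}(h)=c_j(h')=\alpha_j^\vee$ and $c_{j-1}(e)=c_j(e')=0$. On $\mathfrak r_j$, the maps $c_{j-1}$ and $c_j$ agree and take values in $\ker\alpha_j$. By (3.1), $c_j=s_jc_{j-1}$ on $\mathfrak k_j$. Therefore the maps $\theta_j=s_1\cdots s_j\,c_j$ satisfy $\theta_j=\theta_{j-1}$ on $\mathfrak k_j$.

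For $a\in\mathfrak b_i$ and $b\in\mathfrak b_j$ put
$$\langle a,b\rangle_{ij}=(a,b)-(\theta_ia,\theta_jb).$$
This vanishes when $i=j$, by invariance of the form. On $\bigoplus\mathfrak b_j$ define
$$Q(a,b)=\sum_{i<j}\langle a_i,b_j\rangle_{ij}.$$

Suppose $a$ has entries $\kappa,-\kappa$ in positions $i-1,i$, with $\kappa\in\mathfrak k_i$, and zero elsewhere. Then the sum reduces to $\langle\kappa,b_i\rangle_{ii}=0$. If instead $b$ has this form, the sum reduces to $-\langle a_{i-1},\kappa\rangle_{i-1,i-1}=0$. Thus $Q$ descends to $\mathcal V\times\mathcal V$. It vanishes for $a\in\mathfrak b_n$ and for $b\in\mathfrak b_0$, so it pairs $\mathcal V/\mathfrak b_n$ with $\mathcal V/\mathfrak b_0$.

Finally, $Q(h_i,h'_j)=0$ for $i>j$, and
$$Q(h_j,h'_j)=(h,h+2zf)-(\alpha_j^\vee,s_j\alpha_j^\vee)=2(\alpha_j^\vee,\alpha_j^\vee)\neq0.$$
So the pairing is perfect. ∎

For a map of vector bundles $\mathcal F\to\mathcal E$, let $\mathrm{Kos}^m(\mathcal F\to\mathcal E)$ be the Koszul complex, with $\Lambda^p\mathcal F\otimes S^{m-p}\mathcal E$ in degree $-p$. Suppose a subbundle of $\mathcal F$ maps isomorphically onto a subbundle of $\mathcal E$. Then dividing both bundles by it induces a quasi-isomorphism of Koszul complexes, because locally it splits off an identity map.

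**Lemma 3.2.** *Let $\mathcal F\to\mathcal E$ be a map of vector bundles on $Y$, with $\mathcal E$ pulled back from $X_w$. The following are equivalent:*

1. *$R\pi_*(\Lambda^p\mathcal F\otimes\omega_Y)[p]$ is connective for all $p$.*
2. *$R\pi_*(\mathrm{Kos}^m(\mathcal F\to\mathcal E)\otimes\omega_Y)$ is connective for all $m$.*

*Proof.* The projection formula gives (1)⇒(2). For the converse, use induction on $m$. The complex $\Lambda^m\mathcal F[m]$ is the cone of the inclusion into $\mathrm{Kos}^m$ of the subcomplex formed by the terms with $p<m$. A cone of connective complexes is connective. ∎

**Theorem 3.3.** *$R^q\pi_*\big(\Omega^p_Y(\log D)(-D)\big)=0$ for $q>p$.*

*Proof.* Steenbrink's vanishing theorem [St, Theorem 2] says that these sheaves vanish for $p+q>n$. Since
$$\Lambda^pT_Y(-\log D)\otimes\omega_Y\cong\Omega_Y^{n-p}(\log D)(-D),$$
this is condition (1) for the map $\mathcal V/\mathfrak b_n\to\bar{\mathfrak g}/\mathfrak b_n$. We have quasi-isomorphisms
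$$\mathrm{Kos}^m(\mathcal V/\mathfrak b_n\to\bar{\mathfrak g}/\mathfrak b_n)\simeq\mathrm{Kos}^m(\mathcal V\to\bar{\mathfrak g})\simeq\mathrm{Kos}^m(\mathcal V/\mathfrak b_0\to\bar{\mathfrak g}/\mathfrak b_0).$$
Applying Lemma 3.2 twice gives $R^q\pi_*(\Omega^p_Y(\log D)\otimes\omega_Y)=0$ for $q>p$. The line bundle $\omega_Y(D)$ is pulled back from $X_w$ [Ku, Proposition 8.1.2], so the theorem follows. ∎

**Corollary 3.4.** *Let $X'\subset X$ be Schubert unions in $G/P$, and let $U\subset X$ be an affine open. Then $\underline{\mathsf H}(U)$ is connective, and $\pi_0\underline{\mathsf H}(U)\to\pi_0\underline{\mathsf H}(U\cap X')$ is onto. In particular, if $U$ satisfies $(*)$, so does $U\cap X'$.*

*Proof.* It suffices to show that the fibre of $\underline{\mathsf H}(U)\to\underline{\mathsf H}(U\cap X')$ is connective, allowing $X'=\emptyset$. The map $G/B\to G/P$ is Zariski locally trivial, so the pair $(X,X')$ is locally a retract of its preimage. We may therefore assume $P=B$.

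By induction we may assume $X\setminus X'=C_w$. Then the fibre of $\underline\Omega^p_X\to\underline\Omega^p_{X'}$ is $R\pi_*\Omega^p_Y(\log D)(-D)$, and Theorem 3.3 applies. ∎

With Lemma 2.1, this proves the last assertion of Theorem A.

## 4. Vanishing on the diagonal

We now prove $(*)$ for the varieties in Theorem A(1) and (2). For a Schubert union of finite type it follows at once from Corollary 3.4, because $G/P$ is itself a smooth Schubert variety.

### 4.1 Cones

Let $G$ be semisimple and simply connected, and let $L$ be ample on $F=G/P$.

**Lemma 4.1.** *$H^q(F,\Omega^p\otimes L)=0$ for $q\ge p$, $q>0$.*

*Proof.* Broer proved that the pullback of a dominant line bundle $L$ to $T^*(G/B)$ has no higher cohomology, and that its sections are generated over $\mathcal O(\mathfrak g)$ by $H^0(G/B,L)$ [Br93, Theorem 2.4 and Proposition 2.6].

The variety $T^*(G/B)$ is the zero fibre of the smooth map $\tilde{\mathfrak g}=G\times^B\mathfrak b\to\mathfrak t$. By graded Nakayama, $L$ has no higher cohomology on $\tilde{\mathfrak g}$, and its sections there are generated by $H^0(G/B,L)$ over $\mathcal O(\tilde{\mathfrak g})$.

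The derived fibre of $\tilde{\mathfrak g}\to\mathfrak g$ over $0$ is $G/B$ with structure sheaf $\bigoplus\Omega^p[p]$. By base change, $H^q(G/B,\Omega^p\otimes L)=0$ for $q>p$, and
$$H^0(L)\otimes H^p(\Omega^p)\longrightarrow H^p(\Omega^p\otimes L)\tag{4.1}$$
is onto on $G/B$. The Gysin maps for $G/B\to F$ are surjective, so both statements hold on $F$.

For $p>0$, the space $H^p(F,\Omega^p)$ is spanned by the classes of proper Schubert subvarieties. An extremal section $\sigma\in H^0(L)$ vanishes on all of these, so it annihilates their classes by the projection formula. The classes are $G$-invariant and $H^0(L)$ is irreducible. Hence (4.1) is zero. ∎

Let $\widehat F$ be the affine cone over $F$, and blow up its vertex. Descent shows that the degree zero part of $\underline{\mathsf H}(\widehat F)$ is $\mathbb C$. In degree $t>0$, the complex $R\Gamma(\widehat F,\underline\Omega^p)$ is an extension of $R\Gamma(F,\Omega^{p-1}\otimes L^t)$ by $R\Gamma(F,\Omega^p\otimes L^t)$. Lemma 4.1 and projective normality show that $\widehat F$ satisfies $(*)$.

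To pass to cones over Schubert unions, we realize them inside a larger flag variety. Write $F\subset\mathbb P(V(\lambda))$, and let $d_i$ be positive integers symmetrizing the Cartan matrix. Add a node $0$ with
$$\langle\alpha_0,\alpha_i^\vee\rangle=-\langle\lambda,\alpha_i^\vee\rangle,\qquad\langle\alpha_i,\alpha_0^\vee\rangle=-d_i\langle\lambda,\alpha_i^\vee\rangle.$$
This defines a symmetrizable Kac–Moody group $G'$. Let $P'$ be the maximal parabolic for the new node, so that $G'/P'\subset\mathbb P(V(\omega_0))$.

The highest weight vector $v_0$ is fixed by $G$, and $f_0v_0$ generates a copy of $V(\lambda)$ under $G$. The Schubert curve $X'_{s_0}$ is the line through $[v_0]$ and $[f_0v_0]$. Sweeping this line by minimal parabolics of $G$ shows that $X'_{ws_0}$ is the projective cone over $X_w$ with vertex $[v_0]$.

So for any Schubert union $X\subset F$, the pair $\widehat X\subset\widehat F$ is an affine open part of a pair of Schubert unions in $G'/P'$. By Corollary 3.4, $\widehat X$ satisfies $(*)$.

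### 4.2 Affine type

Here there is no smooth ambient Schubert variety. Instead we compute $\underline{\mathsf H}$ in the limit over all Schubert unions.

Using products, retracts and Corollary 3.4, it suffices to treat the full affine flag variety $\mathrm{Fl}$ of a simple, simply connected group $G_0$. Let $\mathrm{Gr}$ be its affine Grassmannian.

Fishel, Grojnowski and Teleman [FGT] computed $H^q(\mathrm{Gr},\Omega^p)=\varprojlim_XH^q(X,\Omega^p_X)$. The total cohomology is the completed free algebra on a copy of $\mathbb C[[z]]$ in $H^m(\Omega^m)$ and its de Rham differentials $\mathbb C[[z]]dz$ in $H^m(\Omega^{m+1})$, for each exponent $m$. We need only the consequence
$$H^q(\mathrm{Gr},\Omega^p)=0\quad\text{for }q>p.\tag{4.2}$$

An element of $\gamma$-degree $d$ in the $p$-th summand of $\mathsf H$ or $\underline{\mathsf H}$ will be said to have *weight* $d+p$. All limits below are taken weight by weight.

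**Step 1: a filtration.** The complexes $\mathsf H(N_v)$ and $\underline{\mathsf H}(N_v)$ are finite-dimensional in each weight. The $\gamma$-action extends to a contraction $\mathbb A^1\times N_v\to N_v$. So their $\gamma$-degrees are nonnegative, and their parts of $\gamma$-degree zero equal $\mathbb C$.

Let $\Gamma_v$ be the fibre of $\mathsf H(C_v)\to\mathsf H(C_v\setminus v)$. Let $\mathsf F$ be $\mathsf H$ or $\underline{\mathsf H}$, and put $v=v_i$. Descent, Künneth and (2.1) give
$$\operatorname{fib}\big(\mathsf F(X_i)\to\mathsf F(X_{i-1})\big)=\mathsf F(X\cap U_v)\otimes_{\mathsf H(C_v)}\Gamma_v,$$
$$\mathsf F(N_v)=\mathsf F(X\cap U_v)\otimes_{\mathsf H(C_v)}\mathbb C.$$

In coordinates $y_j$ on $C_v$, the module $\Gamma_v$ has basis $\prod_jy_j^{-a_j}(dy_j)^{\epsilon_j}$, with $a_j\ge1$ and $\epsilon_j\in\{0,1\}$. Each factor has nonnegative $\gamma$-degree and weight at least $1$. The augmentation ideal of $\mathsf H(C_v)$ has negative weights. Filtering $\Gamma_v$ by weight therefore gives:

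> $(\dagger)$ In each weight, $\mathsf F(X)$ has a finite filtration. Its quotients are one copy of $\mathsf F(N_e)$, and shifted copies of $\mathsf F(N_v)$ for $v\ne e$, with weights raised by at least $\ell(v)$ and $\gamma$-degrees not lowered.

The filtration is natural in $X$ and $\mathsf F$, and linear over $\mathsf H(X)$. The same argument applies to Kähler differentials and to partial flag varieties.

**Step 2: the global algebras.** Put
$$\mathsf A=\varprojlim_X\mathsf H(X),\qquad\underline{\mathsf A}=\varprojlim_X\underline{\mathsf H}(X).$$
Since $X$ is projective and paved by affine spaces, $\underline{\mathsf H}(X)=\bigoplus_pH^{2p}(X,\mathbb C)$. It lies in cohomological degree zero and $\gamma$-degree zero, and it stabilizes in each weight as $X$ grows.

The slice $N_v(X)$ is closed in the completed opposite cell. That cell is a pro-unipotent group, so its coordinate ring is polynomial, with finite-dimensional graded pieces. The union of the $N_v(X)$ is Zariski dense in it, because $G_0(\mathbb C[z^{-1}])\to G_0(\mathbb C[z^{-1}]/z^{-r})$ is onto for all $r$. Hence, in any bounded range of degrees, $\mathcal O(N_v(X))$ agrees with this polynomial ring for large $X$.

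By $(\dagger)$, it follows that $\mathsf H(X)$ stabilizes in each weight, and that its stable value can be computed with Kähler differentials. The same holds on $\mathrm{Gr}$. Now (4.2), together with Leray–Hirsch for $\mathrm{Fl}\to\mathrm{Gr}$, shows that $\mathsf A$ is connective.

Again by $(\dagger)$, the map $\mathsf A\to\underline{\mathsf A}$ is an equivalence in $\gamma$-degree zero, so it is onto on $\pi_0$. We conclude that
$$\mathsf A\text{ and }\operatorname{fib}(\mathsf A\to\underline{\mathsf A})\text{ are connective.}\tag{4.3}$$

**Step 3: from global to local.** For a $\gamma$-stable subvariety $Z\subset\mathrm{Fl}$ put
$$\Phi(Z)=\operatorname{cone}\big(\mathsf H(Z)\otimes_{\mathsf A}\underline{\mathsf A}\to\underline{\mathsf H}(Z)\big),\qquad\Phi_v=\varprojlim_X\Phi(N_v(X)).$$
We claim that $\Phi_v=0$ for all $v$.

The algebra $\mathsf A$ has nonnegative weights, finite-dimensional weight spaces, and weight zero part $\mathbb C$. So $\Phi(N_v(X))$ has nonnegative weights and is finite-dimensional in each. In particular the limits are exact. The filtration $(\dagger)$ applies to $\Phi$, and $\varprojlim_X\Phi(X)=0$ by stabilization.

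First we show that the lowest weight of $\Phi_v$ does not depend on $v$. Let $s$ be a simple reflection with $v<vs$. Consider the $\mathbb P^1$-bundle $\mathrm{Fl}\to G/P_s$, and restrict to the cofinal family of Schubert unions pulled back from the base. Let $\mathsf A^s$ and $\underline{\mathsf A}^s$ be the corresponding algebras for the base.

By the projective bundle formula, $\mathsf A$ is free over $\mathsf A^s$ on $1$ and a Chern class, and $\underline{\mathsf A}$ is free over $\underline{\mathsf A}^s$ on the same elements. So $\underline{\mathsf A}=\mathsf A\otimes_{\mathsf A^s}\underline{\mathsf A}^s$, and
$$\Phi(Z)=\operatorname{cone}\big(\mathsf H(Z)\otimes_{\mathsf A^s}\underline{\mathsf A}^s\to\underline{\mathsf H}(Z)\big).$$
Over $G/P_s$ there is an equivariant isomorphism $N_v(X)\cong N_{vs}(X)\times\mathbb A^1$, where the coordinate on $\mathbb A^1$ has positive degree. Hence $\Phi_v=\Phi_{vs}\otimes\mathsf H(\mathbb A^1)$. So $\Phi_v$ and $\Phi_{vs}$ either both vanish or have the same lowest weight. Such steps connect the whole Weyl group.

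Suppose the $\Phi_v$ are nonzero, with common lowest weight $t$. By $(\dagger)$, only $v=e$ contributes to $\varprojlim_X\Phi(X)$ in weight $t$, and this contribution is nonzero. This contradicts $\varprojlim_X\Phi(X)=0$ and proves the claim.

**Step 4: conclusion.** By (4.3), the map $\mathcal O(N_v)\to\pi_0(\mathsf H(N_v)\otimes_{\mathsf A}\underline{\mathsf A})$ is onto for every $X$. By Step 3,
$$\varprojlim_X\mathcal O(N_v(X))\longrightarrow\varprojlim_X\pi_0\underline{\mathsf H}(N_v(X))$$
is onto. The transition maps on the right are onto, by Corollary 3.4 and (2.1). Hence each map $\mathcal O(N_v(X))\to\pi_0\underline{\mathsf H}(N_v(X))$ is onto.

So every slice satisfies $(*)$, and by (2.1) so does $X$. Lemma 2.1 now completes the proof of Theorem A. ∎

*Proof of Corollary B.* A slice is a retract of an affine open subset of $X$, so $R$ is $K_0$-regular in both cases. Hence $K_i(R)=KH_i(R)$ for $i\le0$ [We, IV.12.3.2]. Since $R$ is nonnegatively graded with $R_0=k$, we have $KH(R)\simeq K(k)$. ∎

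## 5. Equivariant invariants

In this section $k$ is arbitrary.

### Proof of Theorem C

Put $S=M\cap B^-$, so that $S=T$ when $M=T$. The group $S$ preserves each $X_i$ and each slice. The categories $D_{qc}(X_i/S)$ are compactly generated, and their compact objects are the perfect complexes [BFN].

Fix $v=v_i$ and $N=N_v$. By (2.1), $N$ is regularly embedded in $X_i$, so $\mathcal O_N$ is perfect even when $X$ is singular.

**Generation.** The twists $\mathcal O_N\otimes\chi$ by characters of $T$ generate the equivariant complexes supported on $N$. Indeed, suppose such a complex $\mathcal G$ is right orthogonal to all of them. Characters generate $D_{qc}(BS)$, so the nonequivariant complex $R\mathrm{Hom}(\mathcal O_N,\mathcal G)$ vanishes. Since $N$ is affine and $\mathcal O_N$ is locally a Koszul complex, $\mathcal G=0$.

The Thomason–Neeman localization theorem now gives a fibre sequence
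$$E(\mathcal D_i)\to E^S(X_i)\to E^S(X_{i-1}),\tag{5.1}$$
where $\mathcal D_i$ is the thick subcategory generated by the objects $\mathcal O_N\otimes\chi$.

**Exceptionality.** Let $\mathfrak u$ be the Lie algebra of the unipotent radical of $S$. The complex $R\mathrm{Hom}_S(\mathcal O_N\otimes\chi,\mathcal O_N\otimes\chi')$ is computed by a spectral sequence starting from
$$\big(\Lambda^\bullet\mathfrak u^*\otimes\Lambda^\bullet T_vC_v\otimes\mathcal O(N)\otimes(\chi'-\chi)\big)^T.$$
Each of the first three factors is $k$ in $\gamma$-degree zero and otherwise has positive degrees. So the complex is $k$ if $\chi=\chi'$. If $\chi\ne\chi'$, it vanishes unless $\langle\chi,\gamma\rangle>\langle\chi',\gamma\rangle$.

The objects $\mathcal O_N\otimes\chi$ thus form a full exceptional collection in $\mathcal D_i$. Since $E$ is finitary, they induce an equivalence $\bigoplus_\chi E(k)\simeq E(\mathcal D_i)$.

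**Splitting.** In particular $K_{-1}(\mathcal D_i)=0$, so the restrictions $K_0^S(X_i)\to K_0^S(X_{i-1})$ are onto. Choose $\xi_i\in K_0^S(X)$ restricting to $[\mathcal O_{N_{v_i}}]$ on $X_i$. By induction using (5.1), the classes $\xi_i\chi$ induce an equivalence
$$\bigoplus_{i,\chi}E(k)\simeq E^S(X).$$
The case $E=K$ shows that these classes are a $\mathbb Z$-basis of $K_0^S(X)$. Thus $K_0^S(X)\otimes E_*(k)\cong E_*^S(X)$.

The map $X/S\to X/M$ is a flag bundle. Pullback and pushforward therefore make $\operatorname{Perf}(X/M)$ a retract of $\operatorname{Perf}(X/S)$, and the isomorphism passes to $M$. Taking $E=K$, $KH$ and $HH(-/k)$ gives the stated comparisons.

**The ring (1.1).** Take $M=T$. Distinct fixed points $v,s_\beta v\in X$ are joined by a curve in $X$ that is fixed pointwise by $\ker\beta$. So restriction to the fixed points lands in the right side of (1.1).

The class $\xi_i$ vanishes at $v_j$ for $j<i$. Its value at $v_i$ is $\prod_\beta(1-e^{-\beta})$, where $\beta$ runs over the tangent weights of $C_{v_i}$. This gives injectivity.

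For these $\beta$, the point $s_\beta v_i$ lies in $X$ and precedes $v_i$, and the factors $1-e^{-\beta}$ are pairwise coprime in $R(T)$. So if a tuple in (1.1) vanishes before $v_i$, its value at $v_i$ is divisible by that of $\xi_i$. Subtracting multiples of the $\xi_i$ in turn gives surjectivity. ∎

### Proof of Theorem D

We use induction on the number of cells. Write $X=X'\sqcup C_w$ with $C_w$ open in $X$. Let $\pi:Y\to X$ be the Bott–Samelson map for the minimal representative of $w$. Write $E^{T'}(X,X')$ for the fibre of restriction to $X'$.

Truncating invariants are nil-invariant and satisfy descent for $T'$-equivariant abstract blowups [ES, Corollaries 5.2.3 and 5.2.6]. Hence $E^{T'}(X,X')$ is the total fibre of the cube $J\mapsto E^{T'}(D_J)$, where $D_J=\bigcap_{j\in J}D_j$ and $D_\emptyset=Y$.

On $Y_j$, the divisor $D_j$ is a section over $Y_{j-1}$. Let $\eta_j$ be $[\mathcal O(-D_j)]$ minus the pullback from $Y_{j-1}$ of its restriction to this section. We view $\eta_j$ in $K_0^T(Y)$; it vanishes on $D_j$. The projective bundle theorem gives
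$$E_*^{T'}(D_J)=\bigoplus_{I\cap J=\emptyset}\Big(\prod_{j\in I}\eta_j\Big)E_*^{T'}(\mathrm{pt}),$$
and the restriction maps are the coordinate projections. So $E_*^{T'}(X,X')$ injects into $E_*^{T'}(Y)$, with image the summand $\eta\,E_*^{T'}(\mathrm{pt})$, where $\eta=\eta_1\cdots\eta_n$.

First take $E=KH$ and $T'=T$, and use Theorem C. We obtain an exact sequence of free $R(T)$-modules
$$0\to R(T)\zeta\to K_0^T(X)\to K_0^T(X')\to0,\qquad\pi^*\zeta=\eta.$$

For general $E$ and $T'$, it follows that the kernel of $E_*^{T'}(X)\to E_*^{T'}(X')$ is $\zeta\,E_*^{T'}(\mathrm{pt})\cong E_*^{T'}(\mathrm{pt})$. This restriction is onto by the inductive hypothesis. The five lemma finishes the proof. ∎

## 6. Negative K-theory of a Schubert divisor

Let $F=\mathrm{Gr}(3,n)$ with $n\ge10$, in characteristic zero. Then $\dim F=3n-9$ and $\omega_F=\mathcal O(-n)$.

**Lemma 6.1.** *If $1\le j\le n-1$ and $a+j\le n$, then $H^*(F,\Omega^a(-j))=0$.*

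*Proof.* The irreducible summands of $\Omega^a$ are indexed by the three-element sets $I\subset\{0,\dots,n-1\}$ with sum $\Sigma=a+3$. By Bott's theorem, the twist of such a summand by $\mathcal O(-j)$ is acyclic unless every $i\in I$ satisfies $i+j\in I$ or $i+j\ge n$.

In that case $I$ is a union of progressions of difference $j$, each ending at a number $\ge n-j$. We show that $\Sigma+j>n+3$, which contradicts $a+j\le n$.

- If there are three progressions, then $\Sigma+j\ge3(n-j)+3+j\ge n+5$.
- If the progressions are $\{x,x+j\}$ and $\{y\}$, then $\Sigma+j=2(x+j)+y\ge\max(n+j,\,3n-3j)\ge n+4$.
- If $I=\{x,x+j,x+2j\}$, then $x+3j\ge n$, so $\Sigma+j=3x+4j\ge4n/3>n+3$. ∎

*Proof of Theorem E.* The divisor $X$ is a hyperplane section, so $\mathbb L_X=[\mathcal O_X(-1)\to\Omega^1_F|_X]$. Resolve $\mathcal O_X$ by $\mathcal O_F(-1)\to\mathcal O_F$. The cone of $\Omega^p_F\to\Lambda^p\mathbb L_X$ is then an iterated extension of the complexes
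$$\Omega_F^a(-j)[j],\qquad j\ge1,\quad a+j\in\{p,p+1\},$$
each occurring once. By Lemma 6.1, they are all acyclic if $p\le n-2$. If $p=n-1$, only $\mathcal O(-n)[n]$ contributes, and it gives $k$ in cohomological degree $2n-9$.

The complement $F\setminus X$ is an affine space. Hence $R\Gamma(F,\Omega^p)\to R\Gamma(X,\underline\Omega^p)$ is an isomorphism for $p<3n-9$. In the notation of Lemma 2.1, we conclude that
$$R\Gamma(X,\mathcal C^p)=0\quad(p\le n-2),\qquad R\Gamma(X,\mathcal C^{n-1})=k[10-2n].$$

By [CHW, Theorem 1.6], the fibre of $K(X)\to KH(X)$ is the cone of the map from cyclic homology over $\mathbb Q$ to its cdh sheafification. The $p$-th Hodge summand of this cone has a filtration with quotients
$$\Omega^r_{k/\mathbb Q}\otimes R\Gamma(X,\mathcal C^{i-r})[2p-i],\qquad0\le r\le i\le p.$$
For $p=n-1$, this summand is therefore $k[9-n]$.

By Theorem D, $KH_i(X)=0$ for $i<0$, and $K_0(X)\to KH_0(X)$ is onto. So the negative homotopy groups of the fibre are the negative K-groups of $X$. Hence $k$ is a direct summand of $K_{9-n}(X)$. ∎
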